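\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Cov}{\mathrm{Cov}}

\begin{document}

\title{Long-time behavior of occupation times\\ in planar asymmetric exclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we prove that, for every finite-range exclusion process on $\Z^2$ with nonzero drift, in equilibrium at density $1/2$, the variance of the occupation time of a site is of exact order $t(\log t)^{2/3}$. This settles a conjecture of Sethuraman, restated by Bernardin, Gon\c{c}alves and Sethuraman. When the asymmetry acts along a single direction, we also identify the constant. The main step is a Chung-Fuchs type formula, with a self-consistent symbol, for the Green function of the second-class particle. Finally, for all these jump rates, we show that the normalized occupation time converges to a Brownian motion.
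\end{abstract}

\section{Introduction}\label{s1}

This paper concerns the amount of time for which a given site is occupied in the two-dimensional asymmetric simple exclusion process. We first describe the model. Let $p:\Z^2\to[0,\infty)$ be a jump rate with $p(0)=0$. The \emph{exclusion process} $\{\eta_t\}_{t\ge0}$ is the Feller process on $\{0,1\}^{\Z^2}$ whose generator acts on local functions by
$$\LL\varphi(\eta):=\sum_{x,y\in\Z^2}p(y-x)\,\eta(x)(1-\eta(y))\,\big(\varphi(\eta^{xy})-\varphi(\eta)\big),$$
where $\eta^{xy}$ is obtained from $\eta$ by exchanging the values at $x$ and $y$ (see \cite[Chapter VIII]{Lig}). We always assume that
\begin{description}
\item[(C1)] the support of $p$ is finite and generates the group $\Z^2$;
\item[(C2)] the \emph{drift} $b:=\sum_z zp(z)$ is not zero.
\end{description}
Bernoulli product measures are invariant, and we start the process from the one with density $1/2$, denoted by $\nu$. The centered \emph{occupation time} of the origin and its variance are
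$$\Gamma_t:=\int_0^t\Big(\eta_s(0)-\frac12\Big)ds,\qquad V(t):=\EE[\Gamma_t^2].$$

Take two copies of a $\nu$-distributed configuration, fill the origin in one of them, empty it in the other, and run both with the same Poisson clocks. At time $t$ they differ at exactly one site $Q_t$, the position of the \emph{second-class particle}. Writing $\sigma_x(\eta):=2\eta(x)-1$ and conditioning on $\eta_0(x)$, we obtain
\begin{equation}\label{eq:cov}
\EE[\sigma_x(\eta_0)\sigma_y(\eta_t)]=\PP(Q_t=y-x),\qquad V(t)=\frac12\int_0^t(t-s)\,\PP(Q_s=0)\,ds.
\end{equation}
Thus the growth of $V(t)$ is a quantitative form of the recurrence problem for $\{Q_t\}_{t\ge0}$.

The study of $\Gamma_t$ goes back to Kipnis \cite{Kip}, who found variance of order $t\log t$ and Gaussian fluctuations for the symmetric process in the plane. In the presence of a drift, the variance is $O(t)$ if the dimension is at least three or the density differs from $1/2$ (see \cite{S00}, \cite{SS} and \cite{Ber}). In our case, the diffusivity $t^{-1}\EE|Q_t|^2$ was predicted in \cite{BKS} to grow like $(\log t)^{2/3}$. On this basis, Sethuraman \cite{S06} conjectured that $V(t)$ is of order $t(\log t)^{2/3}$. The conjecture is restated in \cite[Sections 1.4 and 1.5]{BGS}, where the limit law is also listed as open. The best earlier bounds known to us hold in the sense of Laplace transforms. They place $V(t)$ between $t\log\log t$ and $t\log t$, with the better lower bound $t(\log t)^{1/2}$ when the drift lies on a coordinate axis (see \cite{S06} and \cite{BGS}).

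Much more is known about the diffusivity. Its divergence was proved in \cite{LQSY}, and the exponent $2/3$ in \cite{Yau}. After the work \cite{CMT} and \cite{CKM} on the stochastic Burgers equation, Moulard \cite{Mou} recently obtained its sharp asymptotics, a one-time central limit theorem for $Q_t$ and the scaling limit of the density field. These statements describe $Q_t$ on the scale of its spread, and they do not determine the probability of a single site, which is what (\ref{eq:cov}) requires.

To state our results, put
$$c:=\sum_zp(z)zz^{T},\qquad \tau:=\sum_zp(z)(b_1z_2-b_2z_1)^2 .$$
By (\textbf{C1}) and (\textbf{C2}), the matrix $c$ is positive definite and $\tau>0$. The following condition is assumed only where it is mentioned:
\begin{description}
\item[(C3)] $p(z)=p(-z)$ for every $z$ which is not parallel to $b$.
\end{description}
Our main result is the conjectured law.

\begin{theorem}\label{tm1.1}
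There is a constant $C=C(p)$ such that
$$C^{-1}t(\log t)^{2/3}\le V(t)\le Ct(\log t)^{2/3},\qquad t\ge2.$$
If, in addition, (\textbf{C3}) holds, then, as $t\to\infty$,
$$V(t)=\frac14\Big(\frac{9}{\pi^2\tau}\Big)^{1/3}t(\log t)^{2/3}+O\big(t(\log t)^{7/12}\log\log t\big).$$
\end{theorem}

The second result identifies the limit law, and it does not need (\textbf{C3}).

\begin{theorem}\label{tm1.2}
As $N\to\infty$, the process $\{\Gamma_{Nt}/\sqrt{V(N)}\}_{t\ge0}$ converges in law in $C([0,\infty))$ to a standard Brownian motion.
\end{theorem}

For example, the rates $p(e_1)=1$, $p(\pm e_2)=1/2$ satisfy (\textbf{C3}) with $\tau=1$, while the rates $p(e_1)=p(e_2)=1/2$ do not satisfy it. Without (\textbf{C3}) we obtain the exact order, but we do not prove that $V(t)/(t(\log t)^{2/3})$ converges. We expect that $\tau$ then acquires a non-explicit Green-Kubo correction.

We approach Theorem \ref{tm1.1} through characteristic functions. Let $\TT:=[-\pi,\pi)^2$. Throughout, frequencies in $\TT$ are integrated with respect to the Lebesgue measure divided by $4\pi^2$. Put
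$$\Phi_\lambda(\xi):=\int_0^\infty e^{-\lambda t}\,\EE\big[e^{i\langle\xi,Q_t\rangle}\big]dt,\qquad G(\lambda):=\int_0^\infty e^{-\lambda t}\,\PP(Q_t=0)\,dt=\int_\TT\mathrm{Re}\,\Phi_\lambda(\xi)\,d\xi .$$
For a random walk, $1/\Phi_\lambda-\lambda$ is the symbol, and the last integral is that of Chung and Fuchs \cite{CF}. Like Sandri\'c \cite{San}, we consider this integral for a process whose symbol depends on the state. That paper uses the nonnegativity of the real part of the characteristic function, and compares with a single state-independent symbol, the supremum of the moduli of the frozen symbols. For the second-class particle this supremum is of order $|\xi|$, so its Chung-Fuchs integral converges and gives no information. Our formula involves a self-consistent symbol instead. Define
$$q(\xi):=\sum_zp(z)(1-\cos\langle\xi,z\rangle),\qquad \Delta(v):=\Big((\det c)^{3/2}+\frac{3\tau v}{8\pi}\Big)^{2/3},\qquad g(v):=\frac{\Delta(v)-\det c}{2\tau},$$
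for $\xi\in\TT$ and $v\ge0$, and
$$H_\lambda(\xi):=\lambda+q(\xi)+g\Big(\log_+\frac1{\max\{\lambda,|\xi|^2\}}\Big)\langle b,\xi\rangle^2 .$$
The function $g$ is chosen so that $4g(v)$ is, to leading order, the Chung-Fuchs integral of this same symbol over the frequencies $|\xi|^2>e^{-v}$.

\begin{theorem}\label{tm1.3}
Let $U:=\log(1/\lambda)$. We have $\mathrm{Re}\,\Phi_\lambda\ge0$ and, for all sufficiently small $\lambda$,
$$C^{-1}G(\lambda)\le\int_\TT\frac{d\xi}{H_\lambda(\xi)}\le CG(\lambda),\qquad \int_\TT\frac{d\xi}{H_\lambda(\xi)}=4g(U)+O(\log U).$$
If, in addition, (\textbf{C3}) holds, then
$$\int_\TT\Big|\Phi_\lambda(\xi)-\frac1{H_\lambda(\xi)}\Big|\,d\xi=O(U^{7/12}\log U).$$
\end{theorem}

The frequencies $|\xi|\le\sqrt\lambda\,U$, which include all those seen by a central limit theorem at time $1/\lambda$, contribute only $O(\log U)$ to these integrals. The main term is spread over all the higher scales.

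We prove Theorem \ref{tm1.3} by constructing an approximate solution of $(\lambda-\LL)f=\sigma_0$. The decomposition of this equation by degree comes from \cite{LY}, \cite{LQSY} and \cite{Yau}. The differential equation solved by $g$, and the use of such a multiplier to approximate the resolvent, come from \cite{CMT} (see also \cite{CKM}). The splitting of the antisymmetric part into ``sharp'' and ``flat'' pieces follows \cite{GP} and \cite{CMT}. Two choices keep our argument short. We separate scales so strongly that the sharp part is exactly diagonal, and we use only frequencies so low that the exclusion rule is a negligible perturbation. No result from the papers cited in this paragraph, or from \cite{San} and \cite{Mou}, is used.

The rest of the paper has two sections. In Section \ref{s2} we construct the approximate solution and prove Theorem \ref{tm1.3}. In Section \ref{s3} we show that $G$ varies very slowly, and we deduce Theorems \ref{tm1.1} and \ref{tm1.2} and an extension to other additive functionals.

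\section{The Green function of the second-class particle}\label{s2}

We first collect notation and auxiliary estimates. The letter $C$ and the symbol $O(\cdot)$ refer to constants depending only on $p$. The parameter $\lambda$ is always sufficiently small, and $U=\log(1/\lambda)$. Put
$$s(z):=\frac{p(z)+p(-z)}2,\qquad a(z):=\frac{p(z)-p(-z)}2,\qquad R:=\max\{|z|:p(z)>0\}.$$
Then $|a|\le s$ and, by (\textbf{C1}), $C^{-1}|\xi|^2\le q(\xi)\le C|\xi|^2$ on $\TT$. The Fourier transform is $\hat h(\xi):=\sum_xh(x)e^{-i\langle\xi,x\rangle}$.

The functions $\sigma_A:=\prod_{x\in A}\sigma_x$, with $A\subset\Z^2$ finite, form an orthonormal basis of the real space $L^2(\nu)$. We write $\varphi=\sum_A\varphi(A)\sigma_A$. Let $\HH_n$ be the closed span of the $\sigma_A$ with $|A|=n$, and let $\varphi_n$ be the projection of $\varphi$ on $\HH_n$. When $\sigma_x\ne\sigma_y$, the values at $x$ and $y$ are exchanged at rate $s(y-x)+a(y-x)(\sigma_x-\sigma_y)/2$. Applying this to $\sigma_A$ and using $\sum_za(z)=0$, we get $\LL=S+T-T^*$, where
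\begin{align*}
S\varphi(A)&=\sum_{x\in A,\,y\notin A}s(y-x)\big(\varphi(A^{xy})-\varphi(A)\big),\\
T\varphi(A)&=\sum_{\{x,y\}\subseteq A}a(y-x)\big(\varphi(A\setminus\{y\})-\varphi(A\setminus\{x\})\big),\\
T^*\varphi(A)&=\sum_{x\in A,\,y\notin A}a(y-x)\,\varphi(A\cup\{y\}).
\end{align*}
Here $A^{xy}$ is the image of $A$ under the transposition of $x$ and $y$. These operators are bounded on each $\HH_n$ and map it into $\HH_n$, $\HH_{n+1}$ and $\HH_{n-1}$, respectively. Hence $\HH_n$ lies in the domains of $\LL$ and of its adjoint $\LL^*=S-T+T^*$, which is the generator with rates $p(-\cdot)$. Define
$$\|\varphi\|_{\pm1}^2:=\sum_n\langle\varphi_n,(\lambda-S)^{\pm1}\varphi_n\rangle.$$
Local functions form a core for $\LL$ (see \cite[Section IV.4]{Lig}). Therefore, for $\varphi$ in the domain of $\LL$ and $\psi\in L^2(\nu)$,
\begin{equation}\label{eq:energy}
\langle\varphi,(\lambda-\LL)\varphi\rangle=\|\varphi\|_1^2,\qquad\|(\lambda-\LL)^{-1}\psi\|_1\le\|\psi\|_{-1},
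\end{equation}
and the same holds for $\LL^*$. On $\HH_1$ the operator $-S$ is the Fourier multiplier $q$. So, by (\ref{eq:cov}),
\begin{equation}\label{eq:crude}
G(\lambda)=\langle\sigma_0,(\lambda-\LL)^{-1}\sigma_0\rangle=\|(\lambda-\LL)^{-1}\sigma_0\|_1^2\le\|\sigma_0\|^2_{-1}\le CU .
\end{equation}

\begin{lemma}\label{l2.1}
Let $h$ be a square summable function on $\Z^2\setminus\{0\}$ with values in a Hilbert space, and let $D(h):=\sum_{y,y'\ne0}s(y'-y)|h(y')-h(y)|^2$. Extend $h$ by $h(0):=h(e_1)$. Then, for $|z|\le R$ and $0<\mu\le1/2$,
\begin{enumerate}
\item[(i)] $|h(z)-h(0)|^2\le CD(h)$;
\item[(ii)] $\big|h(0)-\int_{\{|\xi|\le\mu\}}\hat h(\xi)d\xi\big|^2\le C\log(1/\mu)\,D(h)$;
\item[(iii)] $|h(z)|^2\le C\log(1/\mu)\big(\mu\sum_{y\ne0}|h(y)|^2+D(h)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The graph on $\Z^2$ with edges $\{y,y'\}$, $s(y'-y)>0$, stays connected when the origin is removed. Indeed, two non-parallel neighbors $z,z'$ of the origin are joined through $z+z'$, and two parallel ones are both joined in this way to a third. This gives (i), and hence $\int q|\hat h|^2d\xi\le CD(h)$. Claims (ii) and (iii) follow from Fourier inversion and the Cauchy-Schwarz inequality, because $\int_{\{|\xi|>\mu\}}q^{-1}d\xi$ and $\int(\mu+q)^{-1}d\xi$ are at most $C\log(1/\mu)$.
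\end{proof}

The next lemma is a planar version of the estimate behind the graded sector condition of \cite{LY} and \cite{SVY}.

\begin{lemma}\label{l2.2}
Let $m(A)$ be the number of pairs $(x,y)\in A^2$ with $0<|x-y|\le R$. For $n\ge2$ and $\varphi\in\HH_n$,
$$\sum_Am(A)\varphi(A)^2\le Cn\log(n/\lambda)\,\|\varphi\|_1^2.$$
\end{lemma}

\begin{proof}
For $z\ne0$, put $h_x(z):=\big(\sum_{A\ni x,\,x+z}\varphi(A)^2\big)^{1/2}$. If $y,y'\ne x$, then $A\mapsto A^{yy'}$ maps the sets containing $x,y$ bijectively onto those containing $x,y'$. Thus
$$|h_x(y'-x)-h_x(y-x)|^2\le\sum_{A\ni x,\,y}\big(\varphi(A^{yy'})-\varphi(A)\big)^2,$$
and so $\sum_xD(h_x)\le2n\langle\varphi,-S\varphi\rangle$. Also, $\sum_x\sum_{z\ne0}h_x(z)^2\le n^2\|\varphi\|^2$. Apply Lemma \ref{l2.1} (iii) with $\mu=\lambda/n$, and sum over $x$ and $0<|z|\le R$.
\end{proof}

We now drop the exclusion rule and restrict to low frequencies. Put $\varepsilon:=U^{-10}$. For functions on $(\Z^2)^n$, symmetric or not, we use the inner product $\langle F,F'\rangle:=\frac1{n!}\sum_xF(x)F'(x)$. For $\xi=(\xi_1,\dots,\xi_n)\in\TT^n$, let
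$$|\xi|_\lambda:=\max\{\sqrt\lambda,|\xi_1|,\dots,|\xi_n|\}.$$
Let $\FF_n$ be the space of real, symmetric and square summable functions on $(\Z^2)^n$ whose Fourier transform vanishes outside $\{|\xi|_\lambda\le2\varepsilon\}$. On this set we write $g(\xi)$ and $\Delta(\xi)$ for the values of $g$ and $\Delta$ at $v=-2\log|\xi|_\lambda$, and we define
$$q_\lambda(\xi):=\lambda+\sum_jq(\xi_j),\qquad M(\xi):=\sum_j\langle b,\xi_j\rangle^2,\qquad H:=q_\lambda+gM .$$
These functions act on $\FF_n$ as Fourier multipliers, and $H=H_\lambda$ when $n=1$. Note that
\begin{equation}\label{eq:comp}
M\le Cq_\lambda,\qquad M\Delta\le CH,\qquad\Delta\ge\det c>0 .
\end{equation}
For $F\in\FF_n$, put $\|F\|_\pm^2:=\langle F,q_\lambda^{\pm1}F\rangle$.

Let $\xi^{ij}$ be the tuple obtained from $\xi$ by replacing $\xi_i$ and $\xi_j$ with the single entry $\xi_i+\xi_j$. Conversely, let $\xi^{j,\ell}$ be obtained by replacing $\xi_j$ with the two entries $\xi_j/2\pm\ell$. The low-frequency version of $T$ is the operator $B:\FF_n\to\FF_{n+1}$ given by
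$$\widehat{BF}(\xi):=-i\sum_{j<k}\langle b,\xi_j+\xi_k\rangle\hat F(\xi^{jk}),\qquad|\xi|_\lambda\le2\varepsilon .$$
Its adjoint is
\begin{equation}\label{eq:adj}
\widehat{B^*F}(\xi)=\frac i2\sum_j\langle b,\xi_j\rangle\int\hat F(\xi^{j,\ell})\,d\ell,\qquad|\xi|_\lambda\le2\varepsilon .
\end{equation}
Call a pair $\{j,k\}$ \emph{leading} for $\xi$ if $\ell:=(\xi_j-\xi_k)/2$ satisfies $\varepsilon^{-1}|\xi^{jk}|_\lambda\le|\ell|\le\varepsilon$. In that case $|\xi_j|$ and $|\xi_k|$ lie between $(1-\varepsilon)|\ell|$ and $(1+\varepsilon)|\ell|$, while all other entries have modulus at most $\varepsilon|\ell|$. Hence there is at most one leading pair. If there is one, then
\begin{equation}\label{eq:supp}
|\xi|_\lambda\le3\varepsilon/2\quad\text{and}\quad|\xi_j+\xi_k|\le2\varepsilon\ \text{ for all } j\ne k .
\end{equation}
Write $B=B^\sharp+B^\flat$, where $B^\sharp$ keeps only the term of the leading pair. For a bounded, nonnegative, even and symmetric multiplier $\Theta$ in $n+1$ variables, put
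$$\Theta^\sharp(\xi):=\frac12\sum_{j=1}^n\langle b,\xi_j\rangle^2\int_{\{\varepsilon^{-1}|\xi|_\lambda\le|\ell|\le\varepsilon\}}\Theta(\xi^{j,\ell})\,d\ell .$$
Define $\Theta^\flat$ in the same way, integrating over the remaining $\ell$ with $|\xi^{j,\ell}|_\lambda\le2\varepsilon$. Then, as operators on $\FF_n$,
\begin{equation}\label{eq:diag}
(B^\sharp)^*\Theta B^\sharp=\Theta^\sharp,\qquad(B^\flat)^*\Theta B^\flat\le n^2\Theta^\flat .
\end{equation}
The identity follows from (\ref{eq:adj}) and the uniqueness of the leading pair. The inequality is the Cauchy-Schwarz inequality for the sum over the $\binom{n+1}2\le n^2$ pairs.

\begin{lemma}\label{l2.3}
Let $n\le U$ and $\gamma\in\{3/4,1\}$. On $\{\xi\in\TT^n:|\xi|_\lambda\le2\varepsilon\}$ we have
\begin{enumerate}
\item[(i)] $|(1/H)^\sharp-gM|\le CM\log U$;
\item[(ii)] $(\Delta^{\gamma-1}/H)^\sharp\le CM\Delta^\gamma$;
\item[(iii)] $(M\Delta^\gamma/H^2)^\sharp\le\frac34M\Delta^\gamma$;
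\item[(iv)] $(1/q_\lambda)^\flat+(\Delta^{1/4}/H)^\flat\le CM\log U$.
\end{enumerate}
Further, for $n=1$,
\begin{equation}\label{eq:first}
\int_{\{|\xi|\le\varepsilon\}}\frac{d\xi}{H}=4g(U)+O(\log U),\qquad\int_{\{|\xi|\le\varepsilon\}}\frac{\Delta^{\gamma-1}}{H}\,d\xi\le CU^{2\gamma/3}.
\end{equation}
\end{lemma}

\begin{proof}
Put $c_v:=c+2g(v)bb^T$. Since $\det(c+2t\,bb^T)=\det c+2t\tau$, we have $\det c_v=\Delta(v)$. Also, $g'=1/(8\pi\sqrt\Delta)$ and $\Delta'=2\tau g'$, so $g$ and $\Delta$ are increasing and Lipschitz. With $e_\theta:=(\cos\theta,\sin\theta)$,
\begin{equation}\label{eq:angle}
\int_0^{2\pi}\frac{d\theta}{\langle e_\theta,c'e_\theta\rangle}=\frac{2\pi}{\sqrt{\det c'}}
\end{equation}
for every positive definite matrix $c'$. We use this identity for $c'=c+2t\,bb^T$, together with its derivative in $t$. Passing to polar coordinates and putting $v=-2\log|\ell|$, we get
\begin{equation}\label{eq:polar}
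\frac12\int\frac{w(v)\,d\ell}{\langle\ell,c_v\ell\rangle}=\int w(v)g'(v)\,dv,\qquad
\frac12\int\frac{2\langle b,\ell\rangle^2w(v)\,d\ell}{\langle\ell,c_v\ell\rangle^2}=\frac12\int w(v)\frac{\Delta'(v)}{\Delta(v)}\,dv
\end{equation}
for every $w\ge0$ supported in $[0,\infty)$.

Fix $\xi$ and $j$, and write $\rho:=|\xi|_\lambda$ and $\xi':=\xi^{j,\ell}$. The annulus $\rho/\varepsilon\le|\ell|\le\varepsilon$ corresponds to $20\log U\le v\le-2\log\rho-20\log U$. On it, since $n\varepsilon\le1$,
$$q_\lambda(\xi')=\langle\ell,c\ell\rangle+O(\varepsilon|\ell|^2),\quad M(\xi')=2\langle b,\ell\rangle^2+O(\varepsilon|\ell|^2),\quad-2\log|\xi'|_\lambda=v+O(\varepsilon).$$
As $g(v)\le CU$, it follows that $H(\xi')=(1+O(\varepsilon U))\langle\ell,c_v\ell\rangle$ and $\Delta(\xi')=(1+O(\varepsilon))\Delta(v)$. The first identity in (\ref{eq:polar}) now gives (i) and (ii). In (i) we also use that $g(0)=0$, so that $g(\xi)=O(\log U)$ when the annulus is empty. The second identity gives
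$$(M\Delta^\gamma/H^2)^\sharp\le\Big(\frac1{2\gamma}+O(\varepsilon U)\Big)M\Delta^\gamma,$$
which proves (iii), because $1/(2\gamma)\le2/3$.

In (iv), the radius $r=|\ell|$ ranges over a subset of $[0,\rho/\varepsilon]\cup[\varepsilon,2\varepsilon]$. We have $q_\lambda(\xi')\ge(\rho^2+r^2)/C$. Since $|\xi'|_\lambda$ is within a factor $2$ of $\max\{\rho,r\}$, the number $\Delta(\xi')$ is comparable to $d(r):=\Delta(-2\log\max\{\rho,r\})$. By (\ref{eq:comp}),
$$H(\xi')\ge C^{-1}\big(\rho^2+r^2+d(r)\langle b,\ell\rangle^2\big).$$
So, by (\ref{eq:angle}), the integral of $1/H(\xi')$ over the angle is at most $Cd(r)^{-1/2}r^{-1}(\rho^2+r^2)^{-1/2}$. Both $\ell$-integrals in (iv) are therefore at most $C\int(\rho^2+r^2)^{-1/2}dr\le C\log U$, where $r$ runs over the above range.

Finally, let $n=1$. For $\sqrt\lambda/\varepsilon\le|\xi|\le\varepsilon$ and $v=-2\log|\xi|$, we have $H(\xi)=(\frac12+O(\varepsilon))\langle\xi,c_v\xi\rangle$. The disc $|\xi|<\sqrt\lambda/\varepsilon$ contributes $O(\log U)$ to both integrals in (\ref{eq:first}). Thus (\ref{eq:first}) follows from (\ref{eq:polar}).
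\end{proof}

We can now define the approximate solution. Let $\chi\in\FF_1$ have Fourier transform $1_{\{|\xi|\le\varepsilon\}}$, and put
$$F_0:=0,\qquad F_1:=H^{-1}\chi,\qquad F_{n+1}:=H^{-1}B^\sharp F_n,\quad n\ge1 .$$
On the support of $\hat F_n$, both (\ref{eq:supp}) and $|\xi|_\lambda\ge\sqrt\lambda\,\varepsilon^{1-n}$ hold. In particular, $F_n=0$ for $n\ge U/2$.

\begin{proposition}\label{p2.4}
Let $Z_n:=q_\lambda F_n-BF_{n-1}+B^*F_{n+1}-1_{\{n=1\}}\chi$. For all $n\ge1$,
$$\|F_n\|_+^2\le C(3/4)^nU^{2/3},\quad\langle F_n,MF_n\rangle\le C(3/4)^nU^{1/2},\quad\|Z_n\|_-^2\le Cn^2(3/4)^nU^{1/2}\log^2U .$$
\end{proposition}

\begin{proof}
We may assume that $n\le U$. For $\gamma\in\{3/4,1\}$, put $w_n^\gamma:=\langle F_n,M\Delta^\gamma F_n\rangle$ and $e_n^\gamma:=\langle F_n,H\Delta^{\gamma-1}F_n\rangle$. By (\ref{eq:diag}) and Lemma \ref{l2.3} (ii) and (iii), we have $e^\gamma_{n+1}\le Cw^\gamma_n$ and $w^\gamma_{n+1}\le\frac34w^\gamma_n$. By (\ref{eq:comp}) and (\ref{eq:first}), $w_1^\gamma\le Ce_1^\gamma\le CU^{2\gamma/3}$. Hence
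\begin{equation}\label{eq:decay}
w_n^\gamma+e_n^\gamma\le C(3/4)^nU^{2\gamma/3}.
\end{equation}
This gives the first two claims, since $\|F_n\|_+^2\le e_n^1$ and $\langle F_n,MF_n\rangle\le Cw_n^{3/4}$.

Next, the definition of $F_n$ and the identity in (\ref{eq:diag}) yield
$$Z_n=\big((1/H)^\sharp-gM\big)F_n-B^\flat F_{n-1}+(B^\flat)^*F_{n+1}.$$
By Lemma \ref{l2.3} (i) and (\ref{eq:comp}), the squared $\|\cdot\|_-$ norm of the first term is at most $C\langle F_n,MF_n\rangle\log^2U$. By (\ref{eq:diag}) and Lemma \ref{l2.3} (iv), that of the second term is at most $Cn^2\langle F_{n-1},MF_{n-1}\rangle\log U$. For the third term, the same two facts give, for every $\Psi\in\FF_n$,
$$\langle B^\flat\Psi,F_{n+1}\rangle^2\le\langle B^\flat\Psi,\Delta^{1/4}H^{-1}B^\flat\Psi\rangle\,e_{n+1}^{3/4}\le Cn^2\|\Psi\|_+^2\,e_{n+1}^{3/4}\log U .$$
The last claim now follows from (\ref{eq:decay}).
\end{proof}

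It remains to restore the exclusion rule. Define $f\in L^2(\nu)$ by $f(\{x_1,\dots,x_n\}):=F_n(x_1,\dots,x_n)$ for distinct $x_1,\dots,x_n$. Only finitely many $f_n$ are nonzero, so $f$ is in the domain of $\LL$.

\begin{proposition}\label{p2.5}
The function $r:=(\lambda-\LL)f-\sigma_0$ satisfies $\|r\|_{-1}^2\le CU^{2/3}$. Under (\textbf{C3}), it satisfies $\|r\|_{-1}^2\le CU^{1/2}\log^2U$.
\end{proposition}

\begin{proof}
We have $r_n=0$ unless $1\le n\le U$. Fix such an $n$, and $\varphi\in\HH_n$ with $\|\varphi\|_1=1$. We regard $\varphi$ as a symmetric function on $(\Z^2)^n$ which vanishes when two coordinates coincide. This identification preserves inner products. Let $\Pi_j$ be the Fourier projection on $\{|\xi_j|\le2\varepsilon\}$, let $\Pi:=\Pi_1\cdots\Pi_n$, and put $\Psi:=\Pi\varphi\in\FF_n$. We compare $\langle\varphi,r\rangle$ with $\langle\Psi,Z_n\rangle$ in four steps.

\textbf{Step 1.} We show that $\|\Psi\|_+\le2$. Let $\CC_{jk}:=\{x:|x_j-x_k|\le R\}$ and $\CC:=\bigcup_{j\ne k}\CC_{jk}$. A function $h$ on $\Z^2$ with frequencies in a disc of radius $2\varepsilon$ satisfies $\sup|h|^2\le C\varepsilon^2\sum|h|^2$. This gives the following two bounds on operator norms, and Lemma \ref{l2.2} gives the third bound:
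\begin{equation}\label{eq:bern}
\|1_{\CC_{jk}}\Pi_j\|=\|\Pi_j1_{\CC_{jk}}\|\le C\varepsilon,\qquad\|1_\CC\Pi\|=\|\Pi1_\CC\|\le Cn\varepsilon,\qquad\|1_\CC\varphi\|\le CU .
\end{equation}
For $s(z)>0$, let $\nabla_{j,z}\varphi(x)$ be the change in $\varphi$ when $x_j$ is replaced by $x_j+z$. Let $\nabla^\circ_{j,z}\varphi(x)$ be the same quantity if both tuples have distinct coordinates, and zero otherwise. Then
$$\|\varphi\|_1^2=\lambda\|\varphi\|^2+\frac12\sum_{j,z}s(z)\|\nabla^\circ_{j,z}\varphi\|^2,\qquad\|\Psi\|_+^2=\lambda\|\Psi\|^2+\frac12\sum_{j,z}s(z)\|\Pi\nabla_{j,z}\varphi\|^2.$$
The difference $\nabla_{j,z}\varphi-\nabla_{j,z}^\circ\varphi$ vanishes unless exactly one of the two tuples has a repeated coordinate, and then both tuples lie in $\CC$. So it is supported in $\CC$ and has norm at most $2\|1_\CC\varphi\|$. By (\ref{eq:bern}), $\|\Psi\|_+\le1+C\varepsilon U^3\le2$.

\textbf{Step 2.} We treat $\sigma_0$, $S$ and $T^*$. If $n=1$, then
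\begin{equation}\label{eq:src}
|\langle\varphi,\sigma_0\rangle-\langle\Psi,\chi\rangle|\le\int_{\{|\xi|>\varepsilon\}}|\hat\varphi|\,d\xi\le C(\log U)^{1/2}.
\end{equation}
At a tuple $x$ with distinct coordinates, $(\lambda-S)f_n$ and $q_\lambda F_n$ differ by the suppressed jumps, that is, by $\sum_{j\ne k}s(x_k-x_j)\nabla_{j,x_k-x_j}F_n(x)$. This function is supported in $\CC$, and $\nabla_{j,z}F_n=\Pi\nabla_{j,z}F_n$. Hence, by (\ref{eq:bern}),
\begin{equation}\label{eq:S}
|\langle\varphi,(\lambda-S)f\rangle-\langle\Psi,q_\lambda F_n\rangle|\le C\varepsilon U^3\|F_n\|_+ .
\end{equation}
Next, put $J(x):=\sum_j\sum_{y\in\Z^2}a(y-x_j)F_{n+1}(x,y)$. At a tuple with distinct coordinates,
$$J(x)-T^*f_{n+1}(x)=\sum_{j<k}a(x_k-x_j)\big(F_{n+1}(x,x_k)-F_{n+1}(x,x_j)\big).$$
This function is supported in $\CC$ and bounded by $\sum_{j,z}s(z)|\nabla_{n+1,z}F_{n+1}(x,x_j)|$. By the first bound in (\ref{eq:bern}), used in $n+1$ variables, its norm is at most $Cn^{3/2}\varepsilon\|F_{n+1}\|_+$. Further,
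$$\hat J(\xi)=\frac i2\sum_j\int\Big(2\sum_za(z)\sin\frac{\langle\xi_j,z\rangle}2\cos\langle\ell,z\rangle\Big)\hat F_{n+1}(\xi^{j,\ell})\,d\ell .$$
By (\ref{eq:supp}), $J\in\FF_n$, so $\langle\varphi,J\rangle=\langle\Psi,J\rangle$. On the support of the integrand, the expression in parentheses equals $\langle b,\xi_j\rangle+O\big(\varepsilon|\xi_j|\,q_\lambda(\xi^{j,\ell})^{1/2}\big)$. Comparing with (\ref{eq:adj}) and using the Cauchy-Schwarz inequality, we conclude that
\begin{equation}\label{eq:Tstar}
|\langle\varphi,T^*f\rangle-\langle\Psi,B^*F_{n+1}\rangle|\le C\varepsilon U^3\|F_{n+1}\|_+ .
\end{equation}

\textbf{Step 3.} We treat $T$. Let $n\ge2$, $F:=F_{n-1}$ and $\kappa:=1/(2(n-2)!)$. For $x\in\Z^2$ and $z\ne0$, put
$$h_x(z):=(\Pi_3\cdots\Pi_n\varphi)(x,x+z,\cdot)\in\ell^2((\Z^2)^{n-2}).$$
Denote by $(\cdot,\cdot)$ the unweighted inner product in this space. By symmetry, and because $F\in\FF_{n-1}$,
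\begin{equation}\label{eq:T0}
\langle\varphi,Tf\rangle=-\kappa\sum_{x,z}a(z)\big(h_x(z),\nabla_{1,z}F(x,\cdot)\big).
\end{equation}
The increments in $D(h_x)$ move the second coordinate between sites different from the first coordinate. For such moves, $\nabla_{2,z}\varphi-\nabla^\circ_{2,z}\varphi$ is supported in $\bigcup_{j\ge3}\CC_{j2}$. Thus, with $h_x(0):=h_x(e_1)$, we get from (\ref{eq:bern}) that
$$\frac1{n!}\sum_xD(h_x)\le C+Cn^2\varepsilon^2U^2\le C,\qquad\frac1{n!}\sum_x|h_x(0)|^2\le CU^2 .$$
We make three successive replacements in (\ref{eq:T0}). Each error is estimated by the Cauchy-Schwarz inequality, using $\kappa\sqrt{n!(n-1)!}\le n^{3/2}$.
\begin{enumerate}
\item[(a)] Replace $h_x(z)$ by $h_x(0)$. By Lemma \ref{l2.1} (i), the error is at most $Cn^{3/2}\sum_z|a(z)|\,\|\nabla_{1,z}F\|$.
\item[(b)] Replace $\sum_za(z)\nabla_{1,z}$ by the multiplier $i\langle b,\xi_1\rangle$. The two symbols differ by $O(|\xi_1|^3)$, so the error is at most $Cn^{3/2}\varepsilon^2U\|F\|_+$.
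\item[(c)] Replace $h_x(0)$ by $\int_{\{|\xi|\le\varepsilon/2\}}\sum_{z\ne0}h_x(z)e^{-i\langle\xi,z\rangle}d\xi$. The omitted term $z=0$ has norm at most $\varepsilon^2|h_x(0)|$. By Lemma \ref{l2.1} (ii), the error is at most $Cn^{3/2}(\langle F,MF\rangle\log U)^{1/2}$.
\end{enumerate}
The resulting expression is
$$-i\kappa\int_{\{|\xi_2|\le\varepsilon/2\}}\overline{\hat\varphi(\xi)}\,\langle b,\xi_1+\xi_2\rangle\,\hat F(\xi^{12})\,d\xi .$$
By (\ref{eq:supp}), the integrand vanishes unless $|\xi|_\lambda\le2\varepsilon$, so $\hat\varphi$ may be replaced by $\hat\Psi$. Without the restriction on $\xi_2$, the expression would then be $\langle\Psi,BF\rangle$. The integral of $1/q(\xi_2)$ over $\varepsilon/2<|\xi_2|\le2\varepsilon$ is bounded, so the missing part is at most $Cn^{3/2}\|\Psi\|_+\langle F,MF\rangle^{1/2}$. Altogether,
\begin{equation}\label{eq:T}
|\langle\varphi,Tf\rangle-\langle\Psi,BF\rangle|\le Cn^{3/2}\Big(\sum_z|a(z)|\,\|\nabla_{1,z}F\|+\varepsilon\|F\|_++\big(\langle F,MF\rangle\log U\big)^{1/2}\Big).
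\end{equation}

\textbf{Step 4.} The sum over $z$ in (\ref{eq:T}) is always at most $C\|F\|_+$. Under (\textbf{C3}) it involves only vectors $z$ parallel to $b$, and so it is at most $C\langle F,MF\rangle^{1/2}$. By Step 1, $|\langle\Psi,Z_n\rangle|\le2\|Z_n\|_-$. Combining (\ref{eq:src}), (\ref{eq:S}), (\ref{eq:Tstar}) and (\ref{eq:T}) with Proposition \ref{p2.4}, and taking the supremum over $\varphi$, we find that
$$\|r_n\|_{-1}^2\le Cn^3(3/4)^nU^{2/3},$$
with $U^{1/2}\log^2U$ in place of $U^{2/3}$ under (\textbf{C3}). It remains to sum over $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm1.3}]
By (\ref{eq:cov}), the compression of $(\lambda-\LL)^{-1}$ to $\HH_1$ is the Fourier multiplier $\Phi_\lambda$. For $\psi\in\HH_1$, put $\psi^*:=(\lambda-\LL^*)^{-1}\psi$. By (\ref{eq:energy}),
$$\int|\hat\psi|^2\,\mathrm{Re}\,\Phi_\lambda\,d\xi=\langle\psi^*,\psi\rangle=\|\psi^*\|_1^2 .$$
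Hence the continuous even function $\mathrm{Re}\,\Phi_\lambda$ is nonnegative, and $\|\psi^*\|_1^2\le G(\lambda)$ whenever $|\hat\psi|\le1$. Since $f-(\lambda-\LL)^{-1}\sigma_0=(\lambda-\LL)^{-1}r$, we have
$$\int\overline{\hat\psi}\,(\hat F_1-\Phi_\lambda)\,d\xi=\langle\psi^*,r\rangle .$$
Choose for $\hat\psi$ the phase of $\hat F_1-\Phi_\lambda$, which is the Fourier transform of a real function. We obtain
\begin{equation}\label{eq:main}
\int_\TT|\hat F_1-\Phi_\lambda|\,d\xi\le G(\lambda)^{1/2}\|r\|_{-1}.
\end{equation}
The functions $\hat F_1$ and $1/H_\lambda$ agree on $\{|\xi|\le\varepsilon\}$, and their difference has integral $O(\log U)$. So, by (\ref{eq:first}), both $I:=\int\hat F_1\,d\xi$ and $\int H_\lambda^{-1}d\xi$ equal $4g(U)+O(\log U)$, which is of order $U^{2/3}$. By (\ref{eq:main}) and Proposition \ref{p2.5},
$$|G(\lambda)-I|\le C\sqrt{G(\lambda)I}.$$
This forces $C^{-1}I\le G(\lambda)\le CI$. Under (\textbf{C3}), the right-hand side of (\ref{eq:main}) is then at most $CU^{1/3}U^{1/4}\log U$, which is the last claim.
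\end{proof}

\section{Variance and fluctuations of the occupation time}\label{s3}

In this section we pass from Laplace transforms to real time, and from the variance to the law. Both steps rest on the fact that a single dyadic range of times contributes very little to the Green function.

\begin{lemma}\label{l3.1}
We have $0\le G(\lambda)-G(2\lambda)\le C\log U$.
\end{lemma}

\begin{proof}
The function $G$ is nonincreasing, and by the resolvent identity
$$G(\lambda)-G(2\lambda)=\lambda\big\langle(\lambda-\LL^*)^{-1}\sigma_0,(2\lambda-\LL)^{-1}\sigma_0\big\rangle .$$
Since $\LL^*$ is a generator of the same type as $\LL$, it suffices to show that $u:=(\lambda-\LL)^{-1}\sigma_0$ satisfies $\lambda\|u\|^2\le C\log U$. We treat high and low degrees separately.

\textbf{Step 1.} We have $u_0=0$ and $(\lambda-S)u_n-Tu_{n-1}+T^*u_{n+1}=1_{\{n=1\}}\sigma_0$. Take the inner product with $u_n$ and sum over $n\le k$. In view of (\ref{eq:crude}), we get
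$$t_k:=\sum_{n>k}\|u_n\|_1^2=\langle Tu_k,u_{k+1}\rangle,\qquad k\ge1 .$$
By the formula for $T$, the Cauchy-Schwarz inequality and Lemma \ref{l2.2}, for $k\le U^3$,
$$t_{k+1}\le t_k\le C\|u_k\|_1\Big(\sum_Am(A)u_{k+1}(A)^2\Big)^{1/2}\le CU^2\|u_k\|_1\|u_{k+1}\|_1\le CU^2(t_{k-1}-t_{k+1}).$$
Thus $t_{k+1}\le(1+1/(CU^2))^{-1}t_{k-1}$, where $t_0=G(\lambda)\le CU$. Iterating, we obtain
$$\lambda\sum_{n>U^3}\|u_n\|^2\le t_{\lfloor U^3\rfloor}\le CUe^{-U/C}\le C.$$

\textbf{Step 2.} Let $\vartheta_z$ denote translation by $z$. We claim that
\begin{equation}\label{eq:shift}
\|\vartheta_z\psi-\psi\|\le Cn\|\psi\|_1,\qquad\psi\in\HH_n,\ s(z)>0 .
\end{equation}
Order $\Z^2$ by the lexicographic order or its reverse, so that $z>0$. Let $A_j$ be obtained from $A$ by translating its $j$ largest points by $z$. These remain the $j$ largest points, so $A\mapsto A_j$ is injective. Moreover, $A_{j+1}$ is obtained from $A_j$ by one jump of size $z$ to a vacant site. Hence $\sum_A(\psi(A_{j+1})-\psi(A_j))^2\le C\|\psi\|_1^2$, and (\ref{eq:shift}) follows from the triangle inequality.

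Put $\delta:=\sqrt\lambda\,U^4$. Write $\sigma_0=\psi'+\psi''$, where $\psi',\psi''\in\HH_1$ have Fourier transforms $1_{\{|\xi|\le\delta\}}$ and $1_{\{|\xi|>\delta\}}$, and let $u=u'+u''$ be the corresponding decomposition. By (\ref{eq:energy}),
$$\lambda\|u'\|^2\le\|\psi'\|_{-1}^2\le C\log U,\qquad\|u''\|_1^2\le\|\psi''\|_{-1}^2\le CU .$$
The unitary group $\{\vartheta_z\}$ commutes with the resolvent and with the projections on $\HH_n$. So the spectral measure of $u_n''$ for this group is carried by $\{|\xi|>\delta\}$, and
$$\sum_zs(z)\|\vartheta_zu_n''-u_n''\|^2\ge C^{-1}\delta^2\|u''_n\|^2.$$
By (\ref{eq:shift}), $\lambda\sum_{n\le U^3}\|u_n''\|^2\le C\lambda\delta^{-2}U^6\|u''\|_1^2\le C$. Together with Step 1, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm1.1}]
The function $e^{-s/t}-e^{-2s/t}$ is bounded below on $[t,2t]$ by a positive absolute constant. So Lemma \ref{l3.1} gives $\int_t^{2t}\PP(Q_s=0)ds\le C\log\log t$ for large $t$. Moreover, $|(1-x)_+-e^{-x}|\le\min\{x,e^{-x}\}$ for $x\ge0$. Splitting the integral in (\ref{eq:cov}) into dyadic intervals, we obtain
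\begin{equation}\label{eq:taub}
V(t)=\frac t2\big(G(1/t)+O(\log\log t)\big),\qquad t\to\infty .
\end{equation}
The theorem now follows from Theorem \ref{tm1.3}, because $V$ is continuous and positive on $(0,\infty)$ and
$$2g(U)=\frac14\Big(\frac9{\pi^2\tau}\Big)^{1/3}U^{2/3}+O(1).$$
\end{proof}

For Theorem \ref{tm1.2} we need two more lemmas. The first is a rough moment bound, obtained from the forward-backward martingale decomposition (see \cite{LZ} and \cite{SVY}).

\begin{lemma}\label{l3.2}
For $h\ge2$, we have $\EE\big[\sup_{t\le h}\Gamma_t^4\big]\le Ch^2\log^2h$.
\end{lemma}

\begin{proof}
Let $\psi:=(h^{-1}-S)^{-1}\sigma_0=\sum_x\psi(x)\sigma_x$. Its coefficients are summable, and $\hat\psi=(h^{-1}+q)^{-1}$. Hence $\|\psi\|^2\le Ch$ and $\sum_{x,y}p(y-x)(\psi(y)-\psi(x))^2\le C\log h$. We have
$$2\Gamma_t=\frac1h\int_0^t\psi(\eta_s)ds-\int_0^tS\psi(\eta_s)ds .$$
The supremum over $t\le h$ of the modulus of the first term has $L^4$ norm at most $\|\psi\|_{L^4(\nu)}\le C\sqrt h$, by Khintchine's inequality.

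Let $\mathcal M_t:=\psi(\eta_t)-\psi(\eta_0)-\int_0^t\LL\psi(\eta_s)ds$. Let $\mathcal M^*_t$ be the corresponding martingale for the process reversed at time $h$, whose generator is $\LL^*$. Since $\LL+\LL^*=2S$, for each $t\le h$ we have, almost surely,
$$-2\int_0^tS\psi(\eta_s)ds=\mathcal M_t+\mathcal M^*_h-\mathcal M^*_{h-t}.$$
Both martingales have predictable quadratic variation at most $Ch\log h$ on $[0,h]$, and jumps of size at most $C(\log h)^{1/2}$. The claim follows from the Burkholder-Rosenthal inequality.
\end{proof}

The second lemma uses the association between past and future observed in \cite{S00}. The two inequalities are due to Newman \cite{New} and to Newman and Wright \cite{NW}, and we include their short proofs.

\begin{lemma}\label{l3.3}
Let $Y_1,\dots,Y_n$ be the increments of a positive multiple of $\Gamma$ over consecutive time intervals, and let $X_j:=Y_1+\dots+Y_j$. If $\theta_j\in[-\theta,\theta]$ and $x>0$, then
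\begin{enumerate}
\item[(i)] $\big|\EE e^{i\sum_j\theta_jY_j}-\prod_j\EE e^{i\theta_jY_j}\big|\le4\theta^2\sum_{j<k}\Cov(Y_j,Y_k)$;
\item[(ii)] $x\,\PP(\max_{j\le n}|X_j|\ge2x)\le\EE(|X_n|-x)_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
A bounded increasing functional of $\{\eta_s\}_{s\le t}$ and a bounded increasing functional of $\{\eta_s\}_{s\ge t}$ have nonnegative covariance. Indeed, they are independent given $\eta_t$. The process and its time reversal are both exclusion processes, hence preserve order, so both conditional expectations are increasing functions of $\eta_t$. Harris' inequality for $\nu$ now applies.

(i) Let $\zeta$ be the cosine or the sine of $\sum_{j<k}\theta_jY_j$, and let $\zeta'$ be the cosine or the sine of $\theta_kY_k$. The functionals $\theta X_{k-1}\pm\zeta$ and $\theta Y_k\pm\zeta'$ are increasing. Adding the resulting covariance inequalities in pairs gives $|\Cov(\zeta,\zeta')|\le\theta^2\Cov(X_{k-1},Y_k)$. The claim follows by induction on $n$.

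(ii) Let $E_j:=\{\max_{k\le j}X_k\ge2x\}$. Decomposing at the first passage time, we get
$$X_n1_{E_n}\ge2x1_{E_n}+\sum_{j<n}1_{E_j}Y_{j+1}.$$
Each term of the sum has nonnegative mean. Thus $x\PP(E_n)\le\EE(X_n-x)_+$. The same argument applies to $-X_j$, with decreasing functionals.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm1.2}]
Put $k:=\lfloor\log^2N\rfloor$, $h:=N/k$, $X_j:=\Gamma_{jh}/\sqrt{V(N)}$ and $Y_j:=X_j-X_{j-1}$. The sequence $\{Y_j\}$ is stationary. Fix an integer $K\ge1$. By Lemma \ref{l3.1} and (\ref{eq:taub}), the numbers $V(h)/h$, $V(N)/N$ and $V(KN)/(KN)$ differ by $O((\log\log N)^2)$ as $N\to\infty$. By Theorem \ref{tm1.1}, they are of order $(\log N)^{2/3}$. Therefore
\begin{equation}\label{eq:blocks}
k\,\EE Y_1^2\longrightarrow1,\qquad2\sum_{j<j'\le Kk}\Cov(Y_j,Y_{j'})=\frac{V(KN)-KkV(h)}{V(N)}\longrightarrow0 .
\end{equation}
By Lemma \ref{l3.2} and Theorem \ref{tm1.1},
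\begin{equation}\label{eq:lyap}
\frac{k\,\EE\big[\sup_{t\le h}\Gamma_t^4\big]}{V(N)^2}\le\frac{C(\log N)^{2/3}}k\longrightarrow0 .
\end{equation}
In particular, $\sup_{t\le K}|\Gamma_{Nt}/\sqrt{V(N)}-X_{\lfloor kt\rfloor}|$ tends to zero in probability. So it suffices to consider $\{X_{\lfloor kt\rfloor}\}_{t\le K}$.

By Lemma \ref{l3.3} (i) and (\ref{eq:blocks}), the finite-dimensional characteristic functions of this process have the same limits as they would have if the $Y_j$ were independent. By (\ref{eq:blocks}), (\ref{eq:lyap}) and Lyapunov's theorem, these limits are those of a standard Brownian motion $\{W_t\}_{t\ge0}$. Since second moments stay bounded, Lemma \ref{l3.3} (ii) then gives
$$\limsup_{N\to\infty}\PP\Big(\max_{j\le\delta k}|X_j|\ge2x\Big)\le\frac{\EE(|W_\delta|-x)_+}x,\qquad x,\delta>0 .$$
For fixed $x$, the right-hand side is $o(\delta)$ as $\delta\to0$. Together with the stationarity of the increments, this is the usual modulus of continuity criterion for tightness.
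\end{proof}

We end with general additive functionals. For a local function $\varphi$, let $\bar\varphi(\varrho)$ be its mean under the Bernoulli measure with density $\varrho$. It is known that, in dimension two, $\int_0^t\varphi(\eta_s)ds$ has variance $O(t)$ whenever $\bar\varphi(1/2)=\bar\varphi'(1/2)=0$ (see \cite[Proposition 2.1]{BGS} and the references given there). Our results cover the remaining case.

\begin{corollary}
Let $\varphi$ be a local function with $\bar\varphi(1/2)=0$ and $\beta:=\bar\varphi'(1/2)\ne0$. Then the variance of $\int_0^t\varphi(\eta_s)ds$ is asymptotic to $\beta^2V(t)$. Further, the finite-dimensional distributions of $\{V(N)^{-1/2}\int_0^{Nt}\varphi(\eta_s)ds\}_{t\ge0}$ converge to those of $\{\beta W_t\}_{t\ge0}$.
\end{corollary}

\begin{proof}
By the quoted result, the time integral of $\varphi-\beta(\eta(0)-1/2)$ has variance $O(t)$, which is $o(V(t))$ by Theorem \ref{tm1.1}. Now apply Theorem \ref{tm1.2}.
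\end{proof}

\end{document}
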